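\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\Op}{{\rm Op}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\begin{center}
\textbf{\large Adiabatic steady states and the stopping of a heavy quantum particle in a Fermi gas}

\vspace{0.3cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A quantum particle of mass $M$ is sent with a velocity of order one through an ideal Fermi gas in dimension two or three. The density, the pair potential and the temperature, which may be zero, are fixed. We prove that as $M\to\infty$, on time and length scales of order $M$, the particle obeys Newton's equation with the nonlinear drag force of stopping theory, expressed through the exact transport cross section. The potential may be large and may have bound states or a threshold resonance. The gas around the particle follows an adiabatic non-equilibrium steady state, with the velocity in the role of the bias. The main difficulty is that this bias is a quantum observable, and that the particle could run into its own wake. We exclude this by a large deviation form of Cook's estimate.
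\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Generalities}

The subject of this paper is the slowing down of a heavy projectile in an electron gas. The physical theory goes back to Fermi and Teller \cite{FT} and to Lindhard \cite{Li}. In its non-perturbative form \cite{ENR,Si,BS}, one computes the force on a scatterer dragged through the gas at a prescribed constant velocity, and inserts the result into Newton's equation. This presumes that the projectile has a trajectory, and that the gas it meets keeps no memory of earlier collisions. The problem is to deduce the resulting law from the many-body Schr\"odinger equation.

Mathematical results on friction in Hamiltonian systems are of two kinds. In the first, the moving body is classical. It is coupled to a wave field \cite{BDB}, to the mean field of a Bose gas \cite{FGS,FG}, to a free classical gas \cite{CMP,DGL,BLB}, or to a screened Vlasov--Poisson plasma \cite{HW}. In the second, the body is quantum, but the coupling is weak \cite{Er,DK,DS} or of mean field type \cite{LPS}. The model closest to ours is that of Jeblick, Mitrouskas, Petrat and Pickl \cite{JMPP}. They consider a tracer in a planar Fermi gas of very high density, and find free motion to leading order. We know of no derivation of a stopping law for a quantum projectile at fixed density and fixed coupling.

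Theorem \ref{main} gives such a derivation. The velocity is not small, so the result lies outside linear response. Our starting point is the construction of adiabatic non-equilibrium steady states (NESS) by Cornean, Duclos and Purice \cite{CDP}. Their slowly varying bias commutes with the decoupled Hamiltonian. Cook's method therefore applies uniformly in the adiabatic parameter, and the limit state is the free equilibrium state conjugated by a wave operator of the biased system. The same structure appears here in the frame of the projectile. A velocity $u$ adds the bias $-u\cdot k$ to the one-particle Hamiltonian, this bias commutes with $k^2$, and it changes at the rate $1/M$. The drag is the mean force in the corresponding NESS.

What is different is that the bias is an operator, entangled with the gas. Cook's estimate for fermionic fields, as in \cite{Ro}, shows that few excitations converge on any \emph{given} point. This is not enough, since the position of the projectile could be correlated with rare accumulations of them. We count the excitations in a long train of incoming wave packets and bound an exponential moment of their number, by a conjugation in the spirit of \cite{CT}. The resulting probabilities are small enough to be summed over all positions of the projectile. This step uses no information about its trajectory.

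We do not treat the fluctuations around the limiting motion, Coulomb potentials, or interactions between the fermions. The proof also fails in dimension one; see Remark \ref{dimone}.

\subsection{The model}

We set $\hbar=1$ and give the fermions mass $1/2$. On $L^2(\R^d)$ we write $k=-i\nabla$, and $\la x\ra=(1+x^2)^{1/2}$. The projectile has position $X$ and momentum $P$. Formally, the Hamiltonian is
$$\frac{P^2}{2M}+M\Phi(X/M)+\sum_i\big(k_i^2+v(x_i-X)\big).$$

\begin{hypothesis}\label{H1}
The dimension $d$ is $2$ or $3$. The potential $v\in C_0^\infty(\R^d)$ is real and radial. The external potential $\Phi$ is real and smooth, $\Phi(0)=0$, and its derivatives of all orders $\geq1$ are bounded.
\end{hypothesis}

\begin{hypothesis}\label{H2}
The momentum distribution $n:\R^d\to[0,1]$ of the gas has bounded variation and is smooth outside a compact null set $\mathcal Z$. At infinity, $n$ and its derivatives decay faster than any power.
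\end{hypothesis}

This covers the Fermi--Dirac distributions $(1+e^{\beta(k^2-\mu)})^{-1}$, the Fermi ball $1_{|k|\leq k_F}$, and many non-thermal distributions.

The infinite gas is described in the Araki--Wyss representation \cite{AW}. Let $\mathfrak F$ be the fermionic Fock space with two species of annihilation operators $b(k),c(k)$, vacuum $\Omega$ and total number operator $\mathcal N$. Put
$$r=\sqrt n,\quad s=\sqrt{1-n},\quad a(k)=s(k)b(k)+r(k)c^*(k).$$
Then $\Omega$ is the quasi-free state with distribution $n$. The free dynamics is generated by $L_0=L_b-L_c$, where $L_b=\int k^2b^*(k)b(k)\,dk$ and $L_c=\int k^2c^*(k)c(k)\,dk$. On $\mathcal H=L^2(\R^d)\otimes\mathfrak F$ we define
\begin{equation}
H=\frac{P^2}{2M}+M\Phi(X/M)+L_0+I,\qquad I=\int v(x-X)a^*(x)a(x)\,dx .
\end{equation}
Since $v(x)r(k)$ is trace class, $I$ is the sum of a bounded operator and of the second quantization of $s\,v(\cdot-X)\,s$ in the $b$ particles. The latter preserves the particle numbers and is bounded in each sector. Hence $H$ is self-adjoint, and its domain contains $D(P^2)\cap D(|X|)\cap D(L_0)\cap D(\mathcal N)$.

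For $f\in L^2(\R^d)$ and $z\in\R^d$ let
$$b_z(f)=\int\overline{\hat f(k)}\,s(k)e^{ik\cdot z}b(k)\,dk,\qquad c_z(f)=\int\hat f(k)\,r(k)e^{-ik\cdot z}c(k)\,dk .$$
The field seen from the projectile is $\psi(f)=b_X(f)+c_X(f)^*$. It obeys the canonical anticommutation relations, so $\|\psi(f)\|=\|f\|$. For a trace class operator $A=\sum_\nu|f_\nu\ra\la f'_\nu|$ we put $\dG(A)=\sum_\nu\psi(f_\nu)^*\psi(f'_\nu)$. This operator commutes with $X$, and
\begin{equation}\label{comm}
\begin{aligned}
&\|\dG(A)\|\leq\|A\|_1, && [\dG(A),\dG(A')]=\dG([A,A']),\\
&[L_0,\dG(A)]=\dG([k^2,A]),\quad && [P,\dG(A)]=-\dG([k,A]).
\end{aligned}
\end{equation}

\subsection{The state and the macroscopic observables}

The macroscopic position, velocity and time are $q=X/M$, $u=P/M$ and $\tau=t/M$. For $\gamma\in C_0^\infty(\R^{2d})$ let $\Op(\gamma)$ be the Weyl quantization of $\gamma(q,u)$; the effective Planck constant is $M^{-2}$. Its Heisenberg evolution is
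$$\gamma[\tau]=e^{iM\tau H}\Op(\gamma)e^{-iM\tau H}.$$
We use the basic rules of the semiclassical calculus, and semiclassical measures, as in \cite[Ch.~4, 5]{Zw}.

\begin{hypothesis}\label{H3}
The initial vector is $\Psi_0=\xi_M\otimes\Omega$. For every $m\geq0$ the norms $\|\,|q|^m\xi_M\|$ and $\|\,|u|^m\xi_M\|$ are bounded uniformly in $M$. There is a finite measure $\nu$ such that $\la\xi_M,\Op(\gamma)\xi_M\ra\to\int\gamma\,d\nu$ for all $\gamma\in C_0^\infty(\R^{2d})$.
\end{hypothesis}

\subsection{The main result}

Let $h=k^2+v$. Denote by $\sigma_{tr}(|w|)=\int(1-\cos\theta)\,d\sigma$ its transport cross section at momentum $w$, where $d\sigma$ is the exact differential cross section. Define
\begin{equation}\label{drag}
\m(w)=\frac{2|w|\,\sigma_{tr}(|w|)}{(2\pi)^d}\,w,\qquad \D(u)=\int_{\R^d}n(k)\,\m(k-u/2)\,dk .
\end{equation}
By Lemma \ref{lemdrag} below, $\D$ is bounded and Lipschitz. Hence the equations
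\begin{equation}\label{newton}
\dot q=u,\qquad\dot u=-\nabla\Phi(q)+\D(u)
\end{equation}
have a global flow $Z_\tau$ on $\R^{2d}$.

\begin{theorem}\label{main}
Assume Hypotheses \ref{H1}, \ref{H2} and \ref{H3}. For all $\gamma_1,\dots,\gamma_m\in C_0^\infty(\R^{2d})$ and all times $\tau_1,\dots,\tau_m\geq0$, taken in any order,
\begin{equation}\label{mainlimit}
\lim_{M\to\infty}\la\Psi_0,\gamma_1[\tau_1]\cdots\gamma_m[\tau_m]\Psi_0\ra=\int\prod_{i=1}^m\gamma_i\circ Z_{\tau_i}\,d\nu .
\end{equation}
\end{theorem}

\begin{remark}
If $\nu$ is a point mass, the position and the velocity converge in probability to a solution of \eqref{newton}. In general, \eqref{mainlimit} shows that successive measurements find the projectile on a single such solution, whose initial data have the law $\nu$.
\end{remark}

\begin{remark}
Let $v\neq0$, and let $n$ be a Fermi--Dirac distribution or a Fermi ball. Then $\D(u)$ is parallel to $u$, and
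$$u\cdot\D(u)=-\int_{u\cdot w>0}\big(n(w-u/2)-n(w+u/2)\big)\,u\cdot\m(w)\,dw<0\qquad(u\neq0).$$
Indeed, $\sigma_{tr}$ is real analytic and, by the Born approximation at high energy, not identically zero. For $\Phi=0$ the limiting motion is thus along a straight line, with a speed decreasing to zero. For the Fermi ball of density $\varrho$, the divergence theorem gives $\D(u)=-\varrho\,k_F\,\sigma_{tr}(k_F)\,u+o(|u|)$. This is the low velocity stopping formula used in \cite{ENR}.
\end{remark}

\subsection{A useful expression of the drag force}

We use the following standard facts on compactly supported potentials \cite{RS3,Ya}.
\begin{itemize}
\item[(S1)] The projection $\Pi$ on the eigenvectors of $h$ has finite rank. The incoming wave operator $\Xi=\text{s-}\lim_{\sigma\to+\infty}e^{-i\sigma h}e^{i\sigma k^2}$ is an isometry with $\Xi\Xi^*=1-\Pi$.
\item[(S2)] For compactly supported $f$ one has $\widehat{\Xi^*f}(w)=\la\varphi_w,f\ra$, where $\varphi_w$ is the Lippmann--Schwinger solution of $h\varphi_w=w^2\varphi_w$. For bounded $Q$, $\kappa>0$ and any multi-index $\alpha$, the norm $\|\partial_w^\alpha\varphi_w\|_{L^2(Q)}$ is bounded on $|w|\geq\kappa$.
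\item[(S3)] The scattering operator $S$ acts on each energy sphere as a unitary operator $S(w^2)$ on $L^2(\mathbb S^{d-1})$. The kernel of $S(w^2)-1$ is smooth, and its squared modulus is $(|w|/2\pi)^{d-1}$ times the differential cross section.
\end{itemize}
The force exerted by one fermion is $F=\nabla v=-i[h,k]$.

\begin{lemma}\label{lemdrag}
We have $\m(w)=\la\varphi_w,F\varphi_w\ra$ for $w\neq0$. The function $\m$ is bounded, and $\D$ is bounded and Lipschitz.
\end{lemma}
\begin{proof}
Let $\hat g\in C_0^\infty(\R^d\setminus\{0\})$. The derivative of $\la e^{i\sigma h}\Xi g,k\,e^{i\sigma h}\Xi g\ra$ is the expectation of $F$ in $e^{i\sigma h}\Xi g$. Integration over $\sigma\in\R$ gives
$$2\pi\iint\overline{\hat g(w)}\la\varphi_w,F\varphi_{w'}\ra\hat g(w')\,\delta(w^2-w'^2)\,dw\,dw'=\la g,(k-S^*kS)g\ra .$$
So on each energy sphere $k-S^*kS$ has the kernel $\pi|w|^{d-2}\la\varphi_w,F\varphi_{w'}\ra$. By unitarity of $S$, its diagonal equals $\int(w-w')|(S-1)(\omega',\omega)|^2d\omega'$, where $w=|w|\omega$ and $w'=|w|\omega'$. By (S3) and rotation invariance, this is $(|w|/2\pi)^{d-1}\sigma_{tr}\,w$, which proves the formula.

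For $|w|\geq1$, $\m$ is bounded by (S2). For $|w|\leq1$ we have $|\m(w)|\leq C|w|^{3-d}\|S(w^2)-1\|_{HS}^2$. On non-zero angular momenta, the operator $|v|^{1/2}(k^2-\lambda-i0)^{-1}|v|^{1/2}$ is compact and norm continuous in $\lambda\in[0,1]$. Its norm is therefore at most $1/2$ outside a fixed finite set of channels. There the Born series bounds the Hilbert--Schmidt norm of $S-1$ uniformly, while $|S-1|\leq2$ in the other channels. Thus $\m$ is bounded. The claims on $\D$ follow because $n$ is integrable and has bounded variation.
\end{proof}

For a velocity $y\in\R^d$, the biased Hamiltonian is
\begin{equation}\label{boost}
h_y=h-y\cdot k=e^{iy\cdot x/2}\,h\,e^{-iy\cdot x/2}-y^2/4 .
\end{equation}
Let $\Xi_y$ and $\Pi_y$ be the conjugates of $\Xi$ and $\Pi$ by the same boost. Then $\Xi_y$ is the incoming wave operator of $h_y$ relative to $k^2-y\cdot k$. Since $F$ commutes with boosts, the lemma gives
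\begin{equation}\label{ness}
\D(y)={\rm Tr}\big(\Xi_y\,n(k)\,\Xi_y^*\,F\big).
\end{equation}
The density matrix $\Xi_yn(k)\Xi_y^*$ is the analogue of the continuous part of the NESS in \cite{CDP}.

\section{A road map of the proof}

We state three propositions and deduce the theorem from them. Their proofs occupy Sections \ref{seccut}--\ref{secforce}.

Fix $\tau_0>0$ and a small $\varepsilon>0$, and set
$$R=M^{\varepsilon},\qquad K'=R^2,\qquad K=R^4,\qquad T=M^{1/20},\qquad\delta=T^{-2}.$$
All estimates are for large $M$ and are uniform in $0\leq t\leq2M\tau_0$. We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of $M$. We write $A\lle B$ if $A\lesssim M^{C_0\varepsilon}B$ with $C_0$ depending only on $d$. Finitely many such exponents occur, and $\varepsilon$ is chosen so that $C_0\varepsilon<10^{-3}$ for all of them.

\subsection{The regularized dynamics}

Let $Q$ be an open cube containing ${\rm supp}\,v$, and let $e_j$ be the orthonormal basis of $L^2(Q)$ formed by the exponentials $e^{ij\cdot x}$, with $j$ in the dual lattice. Take a real $\zeta\in C_0^\infty(Q)$ equal to one on ${\rm supp}\,v$. Put $f_j=\zeta e_j$, $v_{jl}=\la e_j,ve_l\ra$ and
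\begin{equation}\label{VJ}
V_J=\sum_{|j|,|l|\leq J}v_{jl}|f_j\ra\la f_l|,\qquad F_J=i[k,V_J]=\sum_{|j|,|l|\leq J}v_{jl}\big(|\nabla f_j\ra\la f_l|+|f_j\ra\la\nabla f_l|\big).
\end{equation}
For all $m$ and $\alpha$,
\begin{equation}\label{basis}
|v_{jl}|\lesssim\la j-l\ra^{-m},\qquad|\partial^\alpha\hat f_j(k)|\lesssim\la k-j\ra^{-m},\qquad\|(v-V_J)f\|\lesssim J^{-m}\|f\|_{H^m}.
\end{equation}
Moreover, $I_J=\dG(V_J)$ converges to $I$ on $D(\mathcal N)$ as $J\to\infty$.

Choose a smooth function $e$ which equals $u^2/2$ for $|u|\leq1$, is at least $1/2$ for $|u|\geq1$, and is constant for large $|u|$. Choose $\chi_0\in C_0^\infty(\R^d)$ equal to one for $|x|\leq1$ and to zero for $|x|\geq2$. Define
$$E=MR^2e(u/R),\qquad\Phi_M(q)=\chi_0(q/R^{3/2})\Phi(q),\qquad H_K=E+M\Phi_M(q)+L_0+I_K .$$
The derivatives of $\Phi_M$ of order $\geq1$ are bounded uniformly in $M$, and $H_K-L_0$ is bounded. Let $U(t)=e^{-itH_K}$ and $\Psi(t)=U(t)\Psi_0$.

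\begin{proposition}\label{Pcut}
For every $m$:
\begin{enumerate}
\item $\|\psi(f_j)\Psi(t)\|\lesssim M(R/\la j\ra)^m$, uniformly in $j$;
\item $\|\,|X|^m\Psi(t)\|\lesssim(RM)^m$;
\item $\|e^{-itH}\Psi_0-\Psi(t)\|\lesssim M^{-m}$.
\end{enumerate}
\end{proposition}

\subsection{The incoming particles}

Fix $\kappa>0$ and let $y$ range over a bounded set. Constants may depend on $\kappa$, but not on $y$. We call $g$ a \emph{regular packet} for $y$ if $\hat g$ is smooth, vanishes within distance $\kappa$ of $\mathcal Z\cup\{y/2\}$, and satisfies $|\partial^\alpha\hat g(k)|\lle\la k\ra^{-6}$ for $|\alpha|\leq2$. Put $g_\sigma=e^{i\sigma(k^2-y\cdot k)}g$. In a frame moving with velocity $y$, this packet reaches the origin after the time $\sigma$. The operator
\begin{equation}\label{Nz}
N_z=\int_T^{2T}\big(b_z(g_\sigma)^*b_z(g_\sigma)+c_z(g_\sigma)^*c_z(g_\sigma)\big)\,d\sigma
\end{equation}
counts the particles and holes in a train of such packets aimed at the point $z$. Its norm is $\lle T$. Let $\vartheta(x)=\vartheta_1(x/T^{3/4})$, where $\vartheta_1$ is smooth and non-decreasing, vanishes for $x\leq1$, and equals one for $x\geq2$.

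\begin{proposition}\label{Pmem}
For every regular packet, $\|\vartheta(N_X)\Psi(t)\|\lle T/M$.
\end{proposition}

So among the roughly $T$ modes about to hit the projectile, at most $2T^{3/4}$ are excited, except with small probability.

\subsection{The mean force}

\begin{proposition}\label{Pforce}
Let $\gamma\in C_0^\infty(\R^{2d})$ and $G=\Op(\gamma)$. Uniformly in $0\leq t\leq M\tau_0$,
\begin{equation}\label{avforce}
\frac1T\int_T^{2T}\la\Psi(t+\sigma),G\,\dG(F_K)\Psi(t+\sigma)\ra\,d\sigma=\la\Psi(t),G\,\D(u)\Psi(t)\ra+o(1).
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{main}}

Write $G=\Op(\gamma)$ as a superposition of the operators $e^{i(\eta\cdot q+\eta'\cdot u)}$. Conjugation by such an operator translates $V_K$ by $\eta'/M$. Taylor's formula and \eqref{comm} give
$$\big\|Mi[I_K,G]-\Op(\nabla_u\gamma)\cdot\dG(F_K)\big\|\lle M^{-1}.$$
The cutoffs are inactive on ${\rm supp}\,\gamma$, so the Weyl calculus gives
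$$Mi[E+M\Phi_M,G]=\Op(u\cdot\nabla_q\gamma-\nabla\Phi\cdot\nabla_u\gamma)+o(1).$$
We integrate $\frac d{dt}\la\Psi(t),G\Psi(t)\ra$ over $[0,M\tau]$. Averaging the force term over time shifts in $[T,2T]$ changes the result by $\lle T/M$. Hence, by Proposition \ref{Pforce}, uniformly in $\tau\leq\tau_0$,
\begin{multline}\label{liouville}
\la\Psi(M\tau),G\Psi(M\tau)\ra-\la\Psi_0,G\Psi_0\ra\\
=\int_0^\tau\big\la\Psi(M\tau'),\big(\Op(u\cdot\nabla_q\gamma-\nabla\Phi\cdot\nabla_u\gamma)+\Op(\nabla_u\gamma)\cdot\D(u)\big)\Psi(M\tau')\big\ra\,d\tau'+o(1).
\end{multline}
The integrand is bounded, so the left-hand side is asymptotically equicontinuous in $\tau$. Every sequence $M\to\infty$ thus has a subsequence along which $\Psi(M\tau)$ has a semiclassical measure $\nu_\tau$ for all $\tau\leq\tau_0$. Approximating $\D$ uniformly by smooth functions, we pass to the limit in \eqref{liouville}. We find that $\nu_\tau$ is a weak solution of the continuity equation of \eqref{newton}, with $\nu_0=\nu$.

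This determines $\nu_\tau$. Indeed, let $Z^\epsilon$ be the flow with $\D$ replaced by a mollification $\D^\epsilon$, and test the equation with $\gamma\circ Z^\epsilon_{\tau-\tau'}$. These functions have gradients bounded uniformly in $\epsilon$, so
$$\Big|\int\gamma\,d\nu_\tau-\int\gamma\circ Z^\epsilon_\tau\,d\nu\Big|\lesssim\sup|\D-\D^\epsilon|\to0 .$$
Together with Proposition \ref{Pcut}(3), this proves \eqref{mainlimit} for $m=1$.

For $\tilde\gamma\in C_0^\infty$ and $\lambda\in\mathbb C$, the vector $(1+\lambda\Op(\tilde\gamma))\Psi_0$ satisfies Hypothesis \ref{H3} with the measure $|1+\lambda\tilde\gamma|^2\nu$. By polarization,
$$\lim_{M\to\infty}\big\|(\gamma[\tau]-\Op(\tilde\gamma))\Psi_0\big\|^2=\int|\gamma\circ Z_\tau-\tilde\gamma|^2\,d\nu .$$
We can take $\tilde\gamma$ uniformly close to the continuous, compactly supported function $\gamma\circ Z_\tau$, and $\Op(\tilde\gamma)\Psi_0$ again satisfies Hypothesis \ref{H3}. We may therefore replace the factors in \eqref{mainlimit} one at a time, starting from the right, with arbitrarily small errors. The theorem follows. \qed

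\section{Removal of the cutoffs}\label{seccut}

We write $\ad_SA=[S,A]$. Represent $E$, up to a constant, as a superposition of the operators $e^{i\eta\cdot P}$, and expand $e^{-i\eta\cdot P}Ae^{i\eta\cdot P}$ in $\eta$. This gives
\begin{equation}\label{Ecomm}
\|[E,A]\|\lesssim R\,\|\ad_PA\|,\qquad\big\|[E,A]-[P,A]\cdot\nabla_PE\big\|\lesssim M^{-1}\|\ad_P^2A\|,
\end{equation}
where on the right we take the maximum over components.

\subsection{Proof of Proposition \ref{Pcut}(1)}

The group $U_k(\sigma)=e^{ik\cdot X}U(\sigma)e^{-ik\cdot X}$ is obtained from $U(\sigma)$ by replacing $P$ with $P-k$ in $E$. All derivatives of $E$ with respect to $P$ are $O(R)$, so Duhamel's formula gives
\begin{equation}\label{Uk}
\|\partial_k^\alpha U_k(\sigma)\|\lesssim(1+R\sigma)^{|\alpha|}.
\end{equation}
We have $b(k)\Psi_0=0$ and
$$[b(k),H_K]=k^2b(k)+\sum_{|j|,|l|\leq K}v_{jl}\,s(k)\hat f_j(k)e^{-ik\cdot X}\psi(f_l).$$
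Solving the resulting equation for $b(k)\Psi(t)$, we obtain for every lattice point $p$
\begin{gather*}
b_X(f_p)\Psi(t)=-i\sum_{|j|,|l|\leq K}v_{jl}\int_0^t\mathcal K_{pj}(\sigma)\,\psi(f_l)\Psi(t-\sigma)\,d\sigma,\\
\mathcal K_{pj}(\sigma)=\int\overline{\hat f_p}\,(1-n)\,\hat f_j\,e^{-i\sigma k^2}U_k(\sigma)\,dk .
\end{gather*}
Let $|p|$ be so large that $n$ is smooth on $|k|\geq|p|/4$, and split the integral with $\chi_0(4k/|p|)$. By \eqref{basis}, the inner parts have norms whose sum over $j$ is $O(|p|^{-m})$. In the outer part we integrate by parts against $e^{-i\sigma k^2}$. By \eqref{Uk}, each step gains a factor $C(\sigma^{-1}+R)/|p|$. So this part has norm
$$\lesssim\la p-j\ra^{-m}\big(\la\sigma|p|\ra^{-m}+(R/|p|)^m\big).$$
Also $\|c_X(f_p)\|=\|r\hat f_p\|\lesssim\la p\ra^{-m}$. Let $x_p=\sup_t\|\psi(f_p)\Psi(t)\|$. These numbers are uniformly bounded, and we have shown that for every $m$
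$$x_p\lesssim\la p\ra^{-1}\sum_l\la p-l\ra^{-m}x_l+M(R/\la p\ra)^m .$$
For bounded $p$ this is trivial. Starting from $x_p\lesssim M$, each use of the inequality gains a factor $R/\la p\ra$. The claim follows by induction.

\subsection{Proof of Proposition \ref{Pcut}(2) and (3)}

Suppose that $S$ is self-adjoint and $\|\ad_S^jH_K\|\lesssim B^j$ for all $j\geq1$. Then Duhamel's formula gives $\|\ad_S^jU(t)\|\lesssim(BM)^j$, and hence
$$\|S^m\Psi(t)\|\lesssim\sum_{j=0}^m(BM)^j\|S^{m-j}\Psi_0\|.$$
For a component of $X$ we can take $B=R$, which proves (2). For a component of $P$ we can take $B=K^{d+1}$. For $S=L_c$ and $S=\mathcal N$ we can take $B=1$, because every term of $\ad_S^jI_K$ contains a field $c$ or $c^*$, and $\|\la k\ra^{m}r\hat f_l\|$ decays rapidly in $l$. Thus
\begin{equation}\label{moments}
\|\,|P|^m\Psi(t)\|\lesssim M^{2m},\qquad\|L_c^m\Psi(t)\|+\|\mathcal N^m\Psi(t)\|\lesssim M^m .
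\end{equation}

Next let $H_0=E+L_0$, $Y=H_K-H_0=M\Phi_M+I_K$ and $B=MR^{3/2}$. By \eqref{comm} and \eqref{Ecomm}, $\|\ad_{H_0}^jY\|\lesssim B^{j+1}$ for all $j\geq0$. Expanding $(H_0+Y)^m$ and $(H_K-Y)^m$, we see that the graph norms of $(H_0/B)^m$ and $(H_K/B)^m$ are equivalent, uniformly in $M$. The second is conserved, and $\|H_0^m\Psi_0\|\lesssim M^m$. Therefore $\|H_0^m\Psi(t)\|\lesssim B^m$.

The operators $E$, $H_0$ and $L_c$ commute, $E\leq H_0+L_c$, and $E\geq MR^2/2$ where $|u|\geq R$. Together with (2) and \eqref{moments}, this yields
$$\|1_{|u|\geq R}\Psi(t)\|+\|1_{|q|\geq R^{3/2}}\Psi(t)\|\lesssim R^{-m/2}\qquad\text{for all }m.$$
By the Cauchy--Schwarz inequality and the moment bounds, $(P^2/2M-E)\Psi(t)$ and $M(\Phi-\Phi_M)\Psi(t)$ are $O(M^{-\infty})$. Finally, by (1) and \eqref{basis},
$$\|(I-I_K)\Psi(t)\|\lesssim\sum_{\max(|j|,|l|)>K}|v_{jl}|\,x_l=O(M^{-\infty}).$$
So $\Psi(t)\in D(H)$ and $\|(H-H_K)\Psi(t)\|=O(M^{-\infty})$. Duhamel's formula gives (3). \qed

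\section{Absence of memory}\label{secmem}

Let $g$ be a regular packet and let $\rho$ be $n$ or $1-n$. Then $\rho\hat g$ has $H^2$ norm $\lle1$, so $\|\rho(k)g\|_{L^1}\lle1$. The free dispersive estimate in dimension $d\geq2$ gives, uniformly in $z\in\R^d$,
\begin{equation}\label{disp}
\big|\la e^{i\sigma k^2}e^{-iz\cdot k}\rho(k)g,f\ra\big|\lle\la\sigma\ra^{-1}\big(\|f\|_{L^1}+\|f\|_{L^2}\big).
\end{equation}

\subsection{An exponential Cook estimate}

\begin{lemma}\label{lemexp}
Uniformly in $z\in\R^d$ we have $\|\vartheta(N_z)\Psi(t)\|=O(M^{-\infty})$.
\end{lemma}
\begin{proof}
For $0\leq t'\leq t$ let $N(t')=e^{i(t-t')L_0}N_ze^{-i(t-t')L_0}$. This is \eqref{Nz} with $g_\sigma$ replaced by $e^{i(t-t')k^2}g_\sigma$. It is the second quantization of a positive operator $A_b\oplus A_c$ on the one-particle space of $\mathfrak F$, where
$$A_b=\int_T^{2T}|\eta_\sigma\ra\la\eta_\sigma|\,d\sigma,\qquad\eta_\sigma=s\,e^{-ik\cdot z}e^{i(t-t')k^2}\hat g_\sigma .$$
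The operator $A_c$ is defined in the same way, with $r$ in place of $s$ and with a complex conjugation. The estimates below apply to both.

By \eqref{disp}, $|\la\eta_\sigma,\eta_{\sigma'}\ra|\lle\la\sigma-\sigma'\ra^{-1}$. Schur's test gives $\|A_b\|\lle1$, the logarithm being absorbed in the notation. The norms of $A_b$ and $A_c$ do not depend on $t'$ or $z$. We put $\lambda=(1+\|A_b\|+\|A_c\|)^{-1}$, so that $\lambda^{-1}\lle1$.

For $x\in\R^d$, the field $b_x(f_j)$ annihilates the mode $\eta=s\,e^{-ik\cdot x}\hat f_j$. By \eqref{disp}, uniformly in $x$ and $j$,
\begin{equation}\label{bessel}
\|A_b\eta\|\leq\|A_b\|^{1/2}\Big(\int_T^{2T}|\la\eta_\sigma,\eta\ra|^2d\sigma\Big)^{1/2}\lle\frac{T^{1/2}}{T+t-t'} .
\end{equation}
Conjugation by $e^{\lambda N(t')}$ replaces the mode $\eta$ in an annihilation or creation operator by $e^{\mp\lambda A_b}\eta$, and $\|(e^{\mp\lambda A_b}-1)\eta\|\leq3\lambda\|A_b\eta\|$. The operator $I_K$ is fibered over $X$, and is quadratic in the fields $b_X(f_j)$, $c_X(f_j)$ and their adjoints, with $\sum_{|j|,|l|\leq K}|v_{jl}|\lle1$. Hence
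$$\Delta(t'):=e^{\lambda N(t')}I_Ke^{-\lambda N(t')}-I_K\qquad\text{obeys}\qquad\|\Delta(t')\|\lle\frac{\lambda T^{1/2}}{T+t-t'} .$$

Since $z$ is a fixed point, $N(t')$ commutes with $X$ and $P$. Its time derivative cancels its commutator with $L_0$. So $\tilde\Psi(t')=e^{\lambda N(t')}\Psi(t')$ solves
$$i\partial_{t'}\tilde\Psi=(H_K+\Delta(t'))\tilde\Psi,\qquad\tilde\Psi(0)=\Psi_0 ,$$
where we used $N(0)\Omega=0$. Gronwall's inequality gives
\begin{equation}\label{gron}
\|e^{\lambda N_z}\Psi(t)\|\leq\|\Psi_0\|\exp\int_0^t\|\Delta(t')\|\,dt',\qquad\int_0^t\|\Delta(t')\|\,dt'\lle\lambda T^{1/2}.
\end{equation}
As $\vartheta(x)\leq e^{\lambda(x-T^{3/4})}$, we obtain $\|\vartheta(N_z)\Psi(t)\|\lesssim e^{-\lambda T^{3/4}/2}=O(M^{-\infty})$.
\end{proof}

\begin{remark}\label{dimone}
For $d=1$ the decay in \eqref{disp} is only $\la\sigma\ra^{-1/2}$, and the integral in \eqref{gron} grows like $M^{1/2}$. In one dimension the projectile can meet again a finite fraction of the particles it has reflected, and we do not expect \eqref{newton} to hold in general.
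\end{remark}

\subsection{Proof of Proposition \ref{Pmem}}

The Fourier transform of $\vartheta'$ has bounded $L^1$ norm. Hence, for bounded $B$ and bounded self-adjoint $A,A'$,
\begin{equation}\label{oplip}
\|\vartheta(A)-\vartheta(A')\|\lesssim\|A-A'\|,\qquad\|[B,\vartheta(A)]\|\lesssim\|[B,A]\|.
\end{equation}
Since $\|kg\|\lle1$, we also have $\|N_z-N_{z'}\|\lle T|z-z'|$. Cover the ball $|X|\leq M^2$ by $O(M^{3d})$ disjoint cubes of side $1/M$, with centers $z$. On each cube, $\vartheta(N_X)$ differs from $\vartheta(N_z)$ by $\lle T/M$ in norm. Therefore
$$\|\vartheta(N_X)\Psi(t)\|\lle\frac TM+\Big(\sum_z\|\vartheta(N_z)\Psi(t)\|^2\Big)^{1/2}+\|1_{|X|>M^2}\Psi(t)\|.$$
The last two terms are $O(M^{-\infty})$ by Lemma \ref{lemexp} and Proposition \ref{Pcut}(2). \qed

\section{The adiabatic limit of the force}\label{secforce}

Fix $G=\Op(\gamma)$. Take a real $\chi\in C_0^\infty(\R^d)$ such that $\chi(u)=1$ near ${\rm supp}\,\gamma$. Take a real $\omega\in C_0^\infty(\R^d)$ whose integer translates have squares summing to one. For $y\in\delta\mathbb Z^d$ put
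$$\omega_y=\chi(u)\,\omega\big((u-y)/\delta\big).$$
At most $O(T^6)$ of these operators are non-zero, the corresponding $y$ stay in a bounded set, and $G\sum_y\omega_y^2=G+O(M^{-2})$. Fourier representation of the symbols gives, for any $A$ commuting with $X$,
\begin{equation}\label{slow1}
\|[G,A]\|+\delta\,\|[\omega_y,A]\|\lesssim M^{-1}\|\ad_PA\| .
\end{equation}
This and the Weyl calculus show that $\|[H_K,G]\|+\delta\|[H_K,\omega_y]\|\lle M^{-1}$. So for $0\leq\sigma\leq2T$,
\begin{equation}\label{slow2}
\|[U(\sigma),G]\|\lle T/M,\qquad\|[U(\sigma),\omega_y]\|\lle T^3/M .
\end{equation}
We abbreviate $F'=F_{K'}$ and treat each of its $d$ components separately.

\subsection{Freezing the bias}

\begin{lemma}\label{lemfreeze}
For $0\leq\sigma\leq2T$ and any $\Psi'\in\mathcal H$,
$$\big\|\big(U(\sigma)^*\dG(F')U(\sigma)-\dG(e^{i\sigma h_y}F'e^{-i\sigma h_y})\big)\omega_y\Psi'\big\|\lle T^{-1}\|\omega_y\Psi'\|+T^4M^{-1}\|\Psi'\| .$$
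\end{lemma}
\begin{proof}
Let $A(\sigma')=e^{i(\sigma-\sigma')h_y}F'e^{-i(\sigma-\sigma')h_y}$. By \eqref{comm}, the operator in parentheses equals
$$i\int_0^\sigma U(\sigma')^*\Big(\big[E-y\cdot P,\dG(A(\sigma'))\big]+\dG\big([V_K-v,A(\sigma')]\big)\Big)U(\sigma')\,d\sigma' .$$
The group $e^{i\sigma h_y}$ is bounded on every $H^m$, uniformly in $\sigma$ and $y$. So $A(\sigma')$ is a sum of $\lle1$ rank one operators, built from vectors with $H^m$ norm $\lesssim(K')^{m+1}$. By \eqref{basis} and $K=(K')^2$, the second term in the integrand is $O(M^{-\infty})$.

By \eqref{Ecomm}, the first term is $[P,\dG(A)]\cdot(\nabla_PE-y)$ up to an error $\lle M^{-1}$, and $\|[P,\dG(A)]\|\lle1$. On the support of $\omega_y$ we have $\nabla_PE=u$ and $|u-y|\lesssim\delta$. Using \eqref{slow2} twice,
$$\|(\nabla_PE-y)U(\sigma')\omega_y\Psi'\|\lle\delta\|\omega_y\Psi'\|+T^3M^{-1}\|\Psi'\| .$$
Integration over $\sigma'$ completes the proof.
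\end{proof}

\subsection{Proof of Proposition \ref{Pforce}}

\noindent{\sf Reduction to a fixed bias:} We first replace $F_K$ by $F'$ in \eqref{avforce}. The difference consists of the terms of \eqref{VJ} with $\max(|j|,|l|)>K'$. If $\min(|j|,|l|)<K'/2$, then $v_{jl}=O(M^{-\infty})$. Otherwise we let $\psi(f_l)$ act on $\Psi(t+\sigma)$, or $\psi(f_j)$ act on $G^*\Psi(t+\sigma)$. Proposition \ref{Pcut}(1) and \eqref{slow1} bound the total by $\lle M^{-1}$.

Put
$$\Psi_y=\omega_y\Psi(t),\qquad\Psi'_y=\omega_yG^*\Psi(t),\qquad\la A\ra_y=\frac1T\int_T^{2T}e^{i\sigma h_y}Ae^{-i\sigma h_y}d\sigma .$$
Note that
\begin{equation}\label{orth}
\sum_y\|\Psi'_y\|\,\|\Psi_y\|\lesssim1 .
\end{equation}
We move $G$ past $U(\sigma)$, insert $\sum_y\omega_y^2$, and move one factor $\omega_y$ to the right using \eqref{slow1} and \eqref{slow2}. Then we apply Lemma \ref{lemfreeze}. Up to an error $\lle T^{-1}+T^{10}/M=o(1)$, the left-hand side of \eqref{avforce} equals
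\begin{equation}\label{cells}
\sum_y\la\Psi'_y,\dG(\la F'\ra_y)\Psi_y\ra .
\end{equation}
By \eqref{orth}, we may change $\la F'\ra_y$ by any operator whose trace norm is small uniformly in $y$.

\medskip
\noindent{\sf Bound states and thresholds:} Fix $\kappa>0$. Let $\chi_y(k)$ be smooth with values in $[0,1]$, zero within distance $\kappa$ of $\mathcal Z\cup\{y/2\}$, and one at distance larger than $2\kappa$. We choose its derivatives bounded uniformly in $y$. Write
$$1=\Pi_y+Y_y+\Theta_y,\qquad Y_y=\Xi_y(1-\chi_y)\Xi_y^*,\qquad\Theta_y=\Xi_y\chi_y\Xi_y^* .$$
Then
\begin{equation}\label{split}
F'=\Theta_yF'\Theta_y+\big(\Pi_yF'+F'\Pi_y-\Pi_yF'\Pi_y\big)+\big(Y_yF'(1-\Pi_y)+\Theta_yF'Y_y\big).
\end{equation}
By \eqref{VJ} and \eqref{basis}, $\la k\ra^{-6}F$ is trace class and $\|\la k\ra^{-6}(F'-F)\|_1\to0$. The operators $\Pi_y\la k\ra^6$, $Y_y\la k\ra^6$ and $r(k)\Xi_y^*\la k\ra^6$ are bounded uniformly in $y$, since $\la k\ra^6(h_y-i)^{-3}$ is. So in both parentheses of \eqref{split} we may replace $F'$ by $F$.

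The first parenthesis then becomes $-i[h_y,B_y]$, with $B_y=\Pi_yk+k\Pi_y-\Pi_yk\Pi_y$. This $B_y$ has finite rank and bounded trace norm. The time average of the commutator thus has trace norm $O(1/T)$.

The second parenthesis has trace norm at most $2\|Y_yF\|_1$. By \eqref{boost},
$$\|Y_yF\|_1=\big\|(1-\chi_y)(k+y/2)\;1_{|k|\leq C}\,\Xi^*F\big\|_1 .$$
Here $1_{|k|\leq C}\Xi^*F$ is a fixed trace class operator. The function in front of it is supported in a set whose measure tends to zero with $\kappa$, uniformly in $y$. Hence this norm is at most some $\epsilon(\kappa)$, with $\epsilon(\kappa)\to0$ as $\kappa\to0$.

\medskip
\noindent{\sf The scattering states:} By \eqref{VJ}, $\Theta_yF'\Theta_y$ is a sum of $\lle1$ operators $|\Xi_yg\ra\la\Xi_yg'|$. The vectors $g,g'$ are bounded multiples of $\chi_y\Xi_y^*f$, where $f$ is some $f_j$ or a first derivative of it, with $|j|\leq K'$. They are regular packets. This follows from (S2), \eqref{boost} and the identity $\la\varphi_w,f\ra=\la w\ra^{-6}\la\varphi_w,(1+h)^3f\ra$.

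By the intertwining property, $e^{i\sigma h_y}\Xi_yg=\Xi_yg_\sigma$. On the support of $\hat g$ the velocity $2k-y$ has modulus at least $2\kappa$. Two integrations by parts give $\|vg_\sigma\|\lle\sigma^{-2}$, and Cook's method yields
$$\|(\Xi_y-1)g_\sigma\|\leq\int_\sigma^\infty\|vg_{\sigma'}\|\,d\sigma'\lle T^{-1},\qquad\sigma\geq T .$$
So $\dG(\la\Theta_yF'\Theta_y\ra_y)$ equals, up to $o(1)$ in norm, the sum of the averages over $\sigma\in[T,2T]$ of
\begin{multline}\label{normal}
\psi(g_\sigma)^*\psi(g'_\sigma)=\la g',n(k)g\ra+b_X(g_\sigma)^*b_X(g'_\sigma)+b_X(g_\sigma)^*c_X(g'_\sigma)^*\\
+c_X(g_\sigma)b_X(g'_\sigma)-c_X(g'_\sigma)^*c_X(g_\sigma).
\end{multline}

Let $N_X$ be the operator \eqref{Nz} for $g$ or for $g'$. Since $\|\ad_PN_X\|\lle T$, Proposition \ref{Pmem} together with \eqref{oplip} and \eqref{slow1} gives $\|\vartheta(N_X)\Psi''\|\lle T^3/M$ for $\Psi''=\Psi_y$ and for $\Psi''=\Psi'_y$. Moreover, $N_X\leq2T^{3/4}+\|N_X\|\,\vartheta(N_X)^2$. By the Cauchy--Schwarz inequality,
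$$\frac1T\int_T^{2T}\big(\|b_X(g_\sigma)\Psi''\|+\|c_X(g_\sigma)\Psi''\|\big)d\sigma\lesssim\Big(\frac{\la\Psi'',N_X\Psi''\ra}T\Big)^{1/2}\lle T^{-1/8}\|\Psi''\|+\frac{T^3}M ,$$
and likewise for $g'$. In each of the last four terms of \eqref{normal}, an annihilation operator acts on $\Psi_y$ or, after taking the adjoint, on $\Psi'_y$. By \eqref{orth}, their total contribution to \eqref{cells} is $\lle T^{-1/8}+T^9/M=o(1)$.

The constants in \eqref{normal} add up to ${\rm Tr}\big(\chi_y^2\,n(k)\,\Xi_y^*F'\Xi_y\big)$. We replace $F'$ by $F$ as before. By Lemma \ref{lemdrag}, the trace is then
$$\int\chi_y(k)^2\,n(k)\,\m(k-y/2)\,dk ,$$
which tends to $\D(y)$ as $\kappa\to0$, uniformly in $y$.

\medskip
\noindent{\sf Conclusion:} Letting first $M\to\infty$ and then $\kappa\to0$, we find that \eqref{cells} differs by $o(1)$ from
$$\sum_y\D(y)\la\Psi'_y,\Psi_y\ra=\Big\la\Psi(t),G\sum_y\D(y)\,\omega_y^2\,\Psi(t)\Big\ra=\la\Psi(t),G\,\D(u)\Psi(t)\ra+O(\delta).$$
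The last step uses that $\D$ is Lipschitz. All errors are uniform in $t$, so \eqref{avforce} holds. \qed

\begin{thebibliography}{99}
\bibitem{AW} H. Araki, W. Wyss, Representations of canonical anticommutation relations, Helv. Phys. Acta 37 (1964).
\bibitem{BLB} T. Bodineau, P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.
\bibitem{BS} L. B\"onig, K. Sch\"onhammer, Time-dependent local perturbation in a free-electron gas: exact results, Phys. Rev. B 39 (1989).
\bibitem{BDB} L. Bruneau, S. De Bi\`evre, A Hamiltonian model for linear friction in a homogeneous medium, Commun. Math. Phys. 229 (2002).
\bibitem{CMP} S. Caprino, C. Marchioro, M. Pulvirenti, Approach to equilibrium in a microscopic model of friction, Commun. Math. Phys. 264 (2006).
\bibitem{CT} J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Commun. Math. Phys. 34 (1973).
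\bibitem{CDP} H. D. Cornean, P. Duclos, R. Purice, Adiabatic non-equilibrium steady states in the partition free approach, Ann. Henri Poincar\'e 13 (2012).
\bibitem{DK} W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\geq3$, Commun. Math. Phys. 323 (2013).
\bibitem{DS} M. Duerinckx, C. Shirley, Cherenkov radiation with massive bosons and quantum friction, Ann. Henri Poincar\'e 24 (2023).
\bibitem{DGL} D. D\"urr, S. Goldstein, J. L. Lebowitz, A mechanical model of Brownian motion, Commun. Math. Phys. 78 (1981).
\bibitem{ENR} P. M. Echenique, R. M. Nieminen, R. H. Ritchie, Density functional calculation of stopping power of an electron gas for slow ions, Solid State Commun. 37 (1981).
\bibitem{Er} L. Erd\H os, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field, J. Stat. Phys. 107 (2002).
\bibitem{FT} E. Fermi, E. Teller, The capture of negative mesotrons in matter, Phys. Rev. 72 (1947).
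\bibitem{FG} J. Fr\"ohlich, Z. Gang, Emission of Cherenkov radiation as a mechanism for Hamiltonian friction, Adv. Math. 264 (2014).
\bibitem{FGS} J. Fr\"ohlich, Z. Gang, A. Soffer, Friction in a model of Hamiltonian dynamics, Commun. Math. Phys. 315 (2012).
\bibitem{HW} R. M. H\"ofer, R. Winter, A fast point charge interacting with the screened Vlasov--Poisson system, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{JMPP} M. Jeblick, D. Mitrouskas, S. Petrat, P. Pickl, Free time evolution of a tracer particle coupled to a Fermi gas in the high-density limit, Commun. Math. Phys. 356 (2017).
\bibitem{LPS} J. Lampart, P. Pickl, S. Spruck, Effective dynamics for the Bose polaron in the large-volume mean-field limit, arXiv:2604.11976.
\bibitem{Li} J. Lindhard, On the properties of a gas of charged particles, Mat. Fys. Medd. Dan. Vid. Selsk. 28 (1954).
\bibitem{RS3} M. Reed, B. Simon, Methods of Modern Mathematical Physics III: Scattering Theory, Academic Press, 1979.
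\bibitem{Ro} D. W. Robinson, Return to equilibrium, Commun. Math. Phys. 31 (1973).
\bibitem{Si} P. Sigmund, Kinetic theory of particle stopping in a medium with internal motion, Phys. Rev. A 26 (1982).
\bibitem{Ya} D. R. Yafaev, Mathematical Scattering Theory: Analytic Theory, Amer. Math. Soc., 2010.
\bibitem{Zw} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
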